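\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\title{The sum-product problem and the places of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove new sum-product estimates by using the product formula of a number field in place of incidence geometry. For every $\eps>0$ and every finite $A\subset\mathbb C$, we show that
\begin{align*}
\max\{|A+A|,|AA|\}&\gg_\eps |A|^{\frac{18}{13}-\eps},\\
|A+A||AAA|&\gg_\eps |A|^{3-\eps},\\
|\{(a_1,\dots,a_6)\in A^6: a_1a_2a_3=a_4a_5a_6\}|&\ll_\eps |A|^{3+\eps}|A+A|.
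\end{align*}
The first bound is new even for sets of integers. The other two are optimal, apart from the $\eps$.
\end{abstract}
\maketitle

\section{Introduction}

For non-negative quantities, $X\ll Y$, $Y\gg X$ and $X=O(Y)$ all mean that $X\le CY$ for a constant $C$. A subscript indicates a parameter on which $C$ may depend. The set under study is called $A$, and $N=|A|$. When a parameter $\eps\in(0,1)$ has been fixed, $X\lesssim Y$ and $Y\gtrsim X$ mean that $X\le C(\log N)^CY$, with $C$ depending only on $\eps$. Logarithms are natural.

Erd\H{o}s and Szemer\'edi \cite{ES} asked how small the sets
$$A+A=\{a+b:a,b\in A\},\qquad AA=\{ab:a,b\in A\}$$
can be at the same time. They conjectured that one of them has size $N^{2-o(1)}$. This is open over the integers. Over the reals it was disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, and the true exponent is at most $1.95835$ \cite{ZZW}.

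Lower bounds have come from plane geometry. Elekes \cite{E} obtained the exponent $5/4$ from the Szemer\'edi--Trotter Theorem, and Solymosi \cite{So} reached $4/3$. Konyagin and Shkredov \cite{KS} went past $4/3$ by combining these arguments with higher energies. Murphy, Roche-Newton and Shkredov \cite{MRNS} used the same circle of ideas to pass the threshold $3/2$ for expanders such as $A(A+a)$. After further refinements, including \cite{RS,Bl,Cu}, the best exponent that we know of in the literature is
$$\frac{135}{101}=\frac43+\frac1{303}=1.3366\ldots,$$
due to Zhang, Wang and Zeng \cite{ZWZ}. Our main theorem raises it to $\frac{18}{13}=\frac43+\frac2{39}=1.3846\ldots$.

\begin{theorem}\label{thm:main1}
Let $A\subset\mathbb C$ be finite and let $\eps>0$. Then
$$|A+A|^5|AA|^8\gg_\eps |A|^{18-\eps}.$$
In particular, $\max\{|A+A|,|AA|\}\gg_\eps|A|^{\frac{18}{13}-\eps}$.
\end{theorem}

\subsection{Sketch of the proof of Theorem \ref{thm:main1}}

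We may assume that $A$ lies in a number field. The proof uses no incidence theorem, and rests on two lemmas.

The first is Lemma \ref{lem:cosets}. It says that the sums $x+y$ from any finite set $X$ meet at least $|X|/d^{O(1)}$ cosets of any multiplicative group $\Gamma$ of rank $d\ge2$, even if a few pairs are left out. If $gx,gy\in A$, then $g(x+y)\in A+A$. So for every $X\subseteq A$, many pairs from $X$ have at most about $|A+A|/|X|$ dilates by $\Gamma$ inside $A\times A$.

The proof plays the product formula against the Cauchy--Schwarz inequality. This goes back to Mumford's gap principle \cite{Mu} and to energy proofs of equidistribution \cite{FRL}, and it resembles the Plotkin bound for codes. We owe to \cite{OAI} the idea of specialising a combinatorial problem to a number field and measuring how often two points share a cell at each place.

The second is Lemma \ref{lem:rank}. It finds one group of rank $(\log N)^{O(1)}$ which accounts, up to a small power of $N$, for the representations of a typical element of $AA$. Related structure theorems appear in \cite{BC,PZ,GGMT}. The closest in form is a theorem of Cohen and Zakharov \cite{CZ} for $\mathbb F_2^n$. Since we can afford a polylogarithmic rank, an elementary extremal argument is enough.

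We apply the first lemma to several families of sets $X$. This bounds two higher multiplicative energies. It also produces many solutions of $zu=z'u'$ among which no pair $(z,z')$ occurs more than about $|A+A|^{1/2}$ times. These three facts are fed into the projection argument of Rudnev and Stevens \cite{RS}, in the form that Cushman, Demeter and Wu \cite{CDW} used for convex sets.

\subsection{Further new results}

One of the energy bounds is of independent interest. Let $T_3^\times(A)$ be the number of solutions of $a_1a_2a_3=a_4a_5a_6$ in $A$.

\begin{theorem}\label{thm:main2}
Let $A\subset\mathbb C$ be finite and let $\eps>0$. Then
$$T_3^\times(A)\ll_\eps |A|^{3+\eps}|A+A|.$$
\end{theorem}

The Cauchy--Schwarz inequality gives $T_3^\times(A)\ge|A|^6/|AAA|$, and hence the following.

\begin{cor}\label{cor:AAA}
Let $A\subset\mathbb C$ be finite and let $\eps>0$. Then $|A+A||AAA|\gg_\eps|A|^{3-\eps}$. In particular, $\max\{|A+A|,|AAA|\}\gg_\eps|A|^{\frac32-\eps}$.
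\end{cor}

A geometric progression shows that Theorem \ref{thm:main2} and the first bound of Corollary \ref{cor:AAA} are optimal up to the $\eps$. For positive reals, the main theorem of \cite{CDW}, applied to the graph of the logarithm, gives both statements with $A+A+A$ in place of $A+A$. We have not been able to replace $AAA$ by $AA$.

\subsection{The structure of the rest of this paper}

Section \ref{sec:notation} collects what we need about number fields. The two main lemmas are proved in sections \ref{sec:cosets} and \ref{sec:rank}. Theorem \ref{thm:main2} is proved in section \ref{sec:thm2} and is used in section \ref{sec:thm1} to deduce Theorem \ref{thm:main1}.

\section{Notation and preliminary results}\label{sec:notation}

We write $r_{A/A}(\lambda)$ and $r_{AA}(\lambda)$ for the number of pairs in $A\times A$ with ratio or product $\lambda$. Shannon entropy is denoted by $H$, and the entropy of an event is that of its indicator. Elements of a finite set are sampled uniformly and independently unless we say otherwise.

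In proving the theorems we may assume that $N\ge3$ and $0\notin A$, since only $O(N^4)$ of the solutions counted by $T_3^\times(A)$ involve $0$. Consider the $\mathbb Q$-algebra generated by $A$ and the inverses of all non-zero numbers of the forms
$$a_1,\quad a_1-a_2,\quad a_1+a_2-a_3-a_4,\quad a_1a_2-a_3a_4,\quad a_1a_2a_3-a_4a_5a_6.$$
By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. This preserves $|A|$, $|A+A|$, $|AA|$ and $T_3^\times(A)$. From now on, therefore, $A\subset K^\times$ for a number field $K$. No constant will depend on $K$.

For each place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Let $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$ otherwise. At an archimedean place we view $K$ as a subfield of $\mathbb C$. We have $\sum_vn_v\iota_v=1$, and the product formula reads
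$$\sum_vn_v\log|g|_v=0\qquad(g\in K^\times).$$
For a finitely supported real function $f$ on the places, put $\|f\|=\sum_vn_v|f(v)|$. Write $\Log g=(\log|g|_v)_v$ and $\|g\|=\|\Log g\|$, which is twice the Weil height of $g$. For a finite non-empty $Z\subset K^\times$ define
$$h(Z)=\E_{z,z'\in Z}\|z/z'\|.$$

Suppose that $\Gamma\le K^\times$ has rank at most $d$, and let $W$ be the real span of $\Log\Gamma$. By Auerbach's lemma, $W$ has a basis of unit vectors $e_i$ whose coordinate functionals $\varphi_i$ have norm one. Put $w_v=\iota_v+\sum_i|e_i(v)|$. Then for all $f\in W$,
\begin{equation}\label{eq:auerbach}
\sum_vn_vw_v\le d+1,\qquad |f(v)|\le w_v\|f\|,\qquad \|f\|\le\sum_i|\varphi_i(f)|.
\end{equation}

Next we define a measure $m_v$ on closed discs, each disc being labelled by its radius $t>0$. If $v$ is non-archimedean, let $m_{v,t}$ be counting measure on the distinct discs of radius $t$ in $K$. If $v$ is archimedean, take discs in $\mathbb C$, and let $m_{v,t}$ be Lebesgue measure on the centre divided by $\pi t^2$. Put $dm_v=dm_{v,t}\,dt/t$. This measure is invariant under translations and under $D\mapsto-D$.

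\begin{lemma}\label{lem:discs}
\textup{(i)} If $Z$ is finite and $0<t_1\le|z-a|_v\le t_2$ for all $z\in Z$, then the discs containing $a$ and some but not all points of $Z$ have measure at most $\log(t_2/t_1)+3\iota_v$.

\textup{(ii)} For distinct $a,b,c\in K$,
$$m_v\{D:a,b\in D,\ c\notin D\}-m_v\{D:a,c\in D,\ b\notin D\}=\log\frac{|a-c|_v}{|a-b|_v}.$$
\end{lemma}

\begin{proof}
The discs of radius $t$ containing $a$ have $m_{v,t}$-measure one. If $v$ is non-archimedean, the discs in (i) have $t_1\le t<t_2$. If $v$ is archimedean, they have $t\ge t_1/2$, and for each $t>t_2$ their $m_{v,t}$-measure is at most $2t_2/t$. Integration gives (i).

The discs of radius $t$ containing $a$ and $b$ have measure $\phi(|a-b|_v/t)$, where $\phi$ is non-increasing, $\phi(0+)=1$ and $\phi(2)=0$. So (ii) is Frullani's integral.
\end{proof}

We also need a weak form of the equidistribution of points of small height, for which see \cite{Bi,FRL}. At an archimedean place, put $\omega_v(z)=z/|z|_v\in\mathbb C$ and $\omega_v(0)=0$.

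\begin{lemma}\label{lem:equi}
If $Z\subset K^\times$ has $n\ge2$ elements, then
$$\sum_{v\mid\infty}n_v\,|\E_{z\in Z}\,\omega_v(z)|^2\ll h(Z)+\frac{\log n}{n}.$$
\end{lemma}

\begin{proof}
For $g\ne0,1$ the product formula gives
$$\sum_vn_v\log\frac{\max(1,|g|_v)}{|1-g|_v}=\frac{\|g\|}2.$$
The non-archimedean terms are non-negative. At an archimedean place write $g=e^{\alpha+i\vartheta}$ and $g^*=e^{-|\alpha|+i\vartheta}$, so that the logarithm equals $-\log|1-g^*|$. Let $s=1-1/n$. Then $|1-sg^*|^2\ge s|1-g^*|^2$. Now average over $g=z/z'$, noting that $g=1$ with probability $1/n$. We get
$$\sum_{v\mid\infty}n_v\,\E\bigl(-\log|1-sg^*|\bigr)\le\frac{h(Z)}2+\frac{1+\log n}n.$$
Expand $-\log|1-sg^*|=\sum_{k\ge1}s^k\re (g^*)^k/k$. Each function $g\mapsto(g^*)^k$ is positive definite on $\mathbb C^\times$, so every term has non-negative mean. For $k=1$ we have $\E\re g^*\ge|\E\,\omega_v(z)|^2-\E|\alpha|$, and the lemma follows.
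\end{proof}

\section{A lower bound on the number of cosets met by a sum set}\label{sec:cosets}

In this section $\Gamma\le K^\times$ has rank at most $d$, where $d\ge2$. Our first main lemma is as follows.

\begin{lemma}\label{lem:cosets}
There is an absolute constant $C$ with the following property. Let $X\subset K^\times$ be finite and non-empty, and let $E\subseteq X\times X$ satisfy $|E|\ge(1-d^{-C})|X|^2$. Then, for some $y\in X$, the non-zero sums $x+y$ with $(x,y)\in E$ meet at least $d^{-C}|X|$ cosets of $\Gamma$.
\end{lemma}

For a finite non-empty $Z\subset K^\times$, let $p_Z(D)=|Z\cap D|/|Z|$. We measure how spread out $Z$ is by
$$s(Z)=\sum_vn_v\int_{D\ni0}p_Z(D)\bigl(1-p_Z(D)\bigr)\,dm_v(D).$$
Equivalently, $s(Z)=\E\,\sigma(z,z')$, where $2\sigma(z,z')$ is the measure, with respect to $\sum_vn_vm_v$, of the discs containing $0$ and exactly one of $z,z'$. Lemma \ref{lem:discs} gives
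\begin{equation}\label{eq:sh}
\sigma(z,z')\ge\tfrac12\|z/z'\|,\qquad s(Z)\le h(Z)+3.
\end{equation}
We first show that a subset of a coset can be cut into large pieces which are noticeably less spread out.

\begin{lemma}\label{lem:split}
Let $c_0>0$, and let $\beta>0$ be sufficiently small in terms of $c_0$. Let $Z$ be a finite subset of a coset of $\Gamma$ with $h(Z)\ge c_0$. Then there are disjoint sets $Z_j\subseteq Z$, of densities $\pi_j\ge\beta$ in $Z$, such that $\sum_j\pi_j\ge1-3\beta$ and
$$s(Z)-\sum_j\pi_js(Z_j)\gg_{c_0}\frac{h(Z)}{d^4\log(1/\beta)}.$$
\end{lemma}

\begin{proof}
Write $h=h(Z)$ and choose $z_0\in Z$ with $\E\|z/z_0\|\le h$. The set $B_L=\{z\in Z:\|z/z_0\|\le L\}$ has density at least $1-h/L$.

Suppose first that the pairs outside $B_{h/\beta}\times B_{h/\beta}$ contribute at least $h/2$ to the expectation defining $h$. Take the single set $Z_1=B_{h/\beta}$. By \eqref{eq:sh},
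$$\pi_1s(Z_1)\le\frac{s(Z)-h/4}{1-\beta}\le s(Z)-\frac h8,$$
and we are done.

Otherwise, let $L$ run through $4h,8h,16h,\dots$, stopping at the first value exceeding $h/\beta$. Let $p(L)$ be the probability that $z,z'\in B_L$ and $\|z/z'\|>L/16$. The pairs in $B_{4h}^2$ contribute at most $h/4+8hp(4h)$ to $h$. For $L\ge8h$, every point of $B_L\setminus B_{L/2}$ is at distance more than $L/4$ from every point of $B_{2h}$. Hence $B_L\setminus B_{L/2}$ has density at most $2p(L)$, and the pairs in $B_L^2\setminus B_{L/2}^2$ contribute at most $8Lp(L)$. So we can fix $L$ such that
\begin{equation}\label{eq:Lp}
Lp(L)\gg h/\log(1/\beta).
\end{equation}

By \eqref{eq:auerbach}, one of the functions $\varphi(z)=\varphi_i(\Log(z/z_0))$ satisfies
$$\P\bigl(z,z'\in B_L,\ |\varphi(z)-\varphi(z')|>L/(16d)\bigr)\ge p(L)/d.$$
Let $a$ be a median of $\varphi$ on $B_L$. After changing the signs of $\varphi$ and $a$ if necessary, the sets
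$$Z_1=\{z\in B_L:\varphi(z)>a+L/(32d)\},\qquad Z_2=\{z\in B_L:\varphi(z)\le a\}$$
have densities $\pi_1\ge p(L)/(4d)$ and $\pi_2\ge3/8$. Let $Z_3$ be the rest of $Z$. The decomposition of variance gives
\begin{equation}\label{eq:var}
s(Z)-\sum_j\pi_js(Z_j)\ge\pi_1\pi_2\sum_vn_vI_v,\qquad I_v=\int_{D\ni0}(p_{Z_1}-p_{Z_2})^2\,dm_v.
\end{equation}

The vector $f=\E_{z\in Z_1}\Log z-\E_{z\in Z_2}\Log z$ lies in $W$, and $\|f\|\ge L/(32d)$. By Lemma \ref{lem:discs}(ii),
$$f(v)=\int_{D\ni0}(p_{Z_2}-p_{Z_1})\,dm_v.$$
By Lemma \ref{lem:discs}(i) and \eqref{eq:auerbach}, the integrand is supported on a set of measure at most $2Lw_v+3\iota_v\ll_{c_0}Lw_v$. Two applications of the Cauchy--Schwarz inequality give
$$(L/d)^2\ll_{c_0}\Bigl(\sum_vn_v(Lw_vI_v)^{1/2}\Bigr)^2\ll Ld\sum_vn_vI_v.$$
Together with \eqref{eq:Lp} and \eqref{eq:var}, this proves the required inequality. Finally, discard any $Z_j$ of density less than $\beta$. This does not increase $\sum_j\pi_js(Z_j)$.
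\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cosets}]
Let $c_1$ be a small absolute constant, and put
$$\delta=c_1d^{-5},\qquad\theta=\delta^2/d,\qquad\beta=\delta\theta.$$
Choose $C$ such that $d^{-C}\le\beta^3/2$ for all $d\ge2$. Implied constants in this proof do not depend on $c_1$.

Suppose that the conclusion fails. At most half of all pairs have sum zero, so $E$ contains a pair with non-zero sum, and therefore $|X|>d^C$. Delete from $X$ each $y$ for which more than $\beta|X|$ pairs $(x,y)$ are missing from $E$. At least half of $X$ remains, and we rename it $X$. Now $|X|\ge\beta^{-3}$. Moreover, for \emph{every} $y\in X$, all but $O(\beta|X|)$ of the sums $x+y$ lie in a union of $O(\beta^3|X|)$ cosets.

\medskip
\emph{Step 1: blocks.}
Let $\mu$ be the uniform measure on $X$. Call a disc $D$ \emph{heavy} if $\mu(D)+\mu(-D)\ge\theta$, and \emph{light} otherwise. Let $t_v(x)>0$ be the least radius of a heavy disc centred at $x$. Say that $(x,y)$ is \emph{$v$-close} if $|x+y|_v<2^{-\iota_v}t_v(x)$.

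For fixed $x$, this event has probability less than $\theta$. The same holds for fixed $y$. Indeed, among the $x$ with $(x,y)$ $v$-close, let $x_0$ maximise $|x+y|_v$. All of them satisfy $|x-x_0|_v<t_v(x_0)$, and so they lie in a light disc.

Call $(x,y)$ \emph{regular} if
$$\sum_{v:\ (x,y)\text{ is $v$-close}}n_vw_v\le\delta.$$
By \eqref{eq:auerbach} and Markov's inequality, a pair is irregular with probability at most $2\delta$, even after fixing either one of its coordinates.

For each $y$, take those $x$ for which $(x,y)$ is regular and $x+y\ne0$, and partition them according to the coset of $x+y$. The classes of size at least $\beta^{-2}$ will be called the \emph{blocks} of $y$. They cover all but $O(\beta|X|)$ of the $x$ with $(x,y)$ regular. With $F$ running over the blocks of $y$, put
$$\bar h=\E_y\sum_F\mu(F)h(F+y),\qquad \bar s=\E_y\sum_F\mu(F)s(F+y).$$

\medskip
\emph{Step 2: refining the blocks.}
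We claim that $\bar h\gg1$. Let $v$ be archimedean, and let $\vartheta$ be the angle between $x$ and $y$. If $x+y\neq0$, then
$$\re\Bigl(\omega_v(x+y)\,\overline{(\omega_v(x)+\omega_v(y))}\Bigr)=\frac{|x|_v+|y|_v}{|x+y|_v}(1+\cos\vartheta)\ge1+\cos\vartheta.$$
If $x+y=0$, both ends are zero. Since $\E\cos\vartheta=|\E\,\omega_v(x)|^2\ge0$, the symmetry between $x$ and $y$ gives
$$\frac12\le\E_y|\E_x\,\omega_v(x+y)|\le O(\delta)+\E_y\sum_F\mu(F)\,|\E_{x\in F}\,\omega_v(x+y)|.$$
Average over the archimedean places, and apply the Cauchy--Schwarz inequality and Lemma \ref{lem:equi}. We find that $1\ll\delta+(\bar h+\beta)^{1/2}$. Hence $\bar h\ge2c_0$ for an absolute constant $c_0>0$, provided that $c_1$ is small.

The blocks with $h(F+y)\ge c_0$ contribute at least half of $\bar h$. Replace each of them by the pieces given by Lemma \ref{lem:split}, and keep the other blocks. We call the resulting sets \emph{refined blocks}. They have size at least $\beta^{-1}$, and for each $y$ they still cover all but $O(\beta|X|)$ of the $x$ with $(x,y)$ regular. If $\bar s'$ is the analogue of $\bar s$ for the refined blocks, then
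\begin{equation}\label{eq:drop}
\bar s-\bar s'\gg\frac{\bar h}{d^4\log(1/\beta)}.
\end{equation}
We will show that the product formula does not allow such a drop.

\medskip
\emph{Step 3: the product formula.}
Choose $x,y\in X$ at random. If $x$ lies in a block of $y$, choose $x'$ at random from that block. Events which mention $x'$ are understood to include its being defined. For a disc $D$, let
\begin{align*}
S(D)&=\P(x\in D,\ -y\in D,\ x'\notin D),\\
G(D)&=\P(x\in D,\ x'\in D,\ -y\notin D,\ x'\ne x).
\end{align*}
Define $S'$ and $G'$ in the same way, using refined blocks. Then $\bar s=\sum_vn_v\int S\,dm_v$, and likewise for $\bar s'$. When $x'\ne x$, apply Lemma \ref{lem:discs}(ii) to $(x,x',-y)$, and the product formula to $(x+y)/(x-x')$. Taking expectations, we obtain
\begin{equation}\label{eq:GS}
\bar s'=\sum_vn_v\int G'\,dm_v.
\end{equation}

\medskip
\emph{Step 4: light discs.}
We claim that
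\begin{equation}\label{eq:light}
\sum_vn_v\int_{D\text{ light}}S\,dm_v\le\delta(\bar h+3)+4\theta.
\end{equation}
Put $g=(x+y)/(x'+y)\in\Gamma$. By Lemma \ref{lem:discs}(i) and \eqref{eq:auerbach}, the discs containing $x$ and $-y$ but not $x'$ have measure at most $w_v(\|g\|+3)$. As $(x,y)$ is regular, the places where it is $v$-close contribute at most $\delta(\bar h+3)$ in expectation.

Now suppose that $(x,y)$ is not $v$-close, and that a light disc contains $x$ and $-y$. This is impossible if $v$ is non-archimedean. If $v$ is archimedean, the disc has radius at least $t_v(x)/4$, and does not contain the disc of radius $t_v(x)$ about $x$. For fixed $x$, the discs which contain $x$ and have these two properties have measure at most
$$\int_{t_v(x)/4}^\infty\min\Bigl(1,\frac{2t_v(x)}t\Bigr)\frac{dt}t<4.$$
A given light disc contains $-y$ with probability less than $\theta$. This proves \eqref{eq:light}.

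\medskip
\emph{Step 5: heavy discs.}
Let $D$ be heavy, and write
$$q=\mu(D),\qquad q'=\mu(-D),\qquad R=q^2(1-q')+q'^2(1-q).$$
By the concavity of $p(1-p)$ we have $S(D)\le q'q(1-q)$. Therefore
\begin{equation}\label{eq:SR}
S(D)+S(-D)\le qq'(2-q-q')=R-(q-q')^2\le R.
\end{equation}

Let $b_y$ be the $\mu$-measure of the part of $D$ not covered by the refined blocks of $y$. Given $y$, the Cauchy--Schwarz inequality shows that $x$ and $x'$, sampled using refined blocks, both lie in $D$ with probability at least $(q-b_y)^2\ge q^2-2qb_y$. The event $x'=x$ accounts for at most $\beta q$ of this. By Steps 1 and 2,
$$\E_y\bigl(b_y1_{-y\notin D}\bigr)\le2\delta\min(q,1-q')+O(\beta)(1-q').$$
It follows that
$$G'(D)\ge q^2(1-q')-4\delta q\min(q,1-q')-O(\beta)q(1-q').$$

Both error terms are $O(\delta R)$. For the first, we have $q^2\le2R$ if $q'\le1/2$, we have $q(1-q')\le2R$ if $q\ge1/2$, and we have $R\ge1/8$ in the remaining case. For the second, $q(1-q')\le2R/\theta$ if $q\ge\theta/2$. If instead $q<\theta/2$, then $q'>\theta/2$ because $D$ is heavy, and so $R\ge q'^2/2\ge q\theta/4$. Adding the same estimate for $-D$ and using \eqref{eq:SR}, we get
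$$G'(D)+G'(-D)\ge(1-O(\delta))\bigl(S(D)+S(-D)\bigr).$$

Integrate this over the heavy discs and sum over $v$. By \eqref{eq:GS} and \eqref{eq:light},
$$\bar s'\ge(1-O(\delta))\bigl(\bar s-\delta(\bar h+3)-4\theta\bigr).$$
Since $\bar s\le\bar h+3\ll\bar h$, this gives $\bar s-\bar s'\ll\delta\bar h$. Comparing with \eqref{eq:drop}, we conclude that $\delta d^4\log(1/\beta)\gg1$. But the left side tends to zero with $c_1$, uniformly in $d$. This is a contradiction.
\end{proof}

We will use Lemma \ref{lem:cosets} only through the next corollary, and we keep the letter $C$ for the constant in that lemma.

\begin{cor}\label{cor:key}
Let $A\subset K^\times$ be finite, and put $\rho(x,y)=|\{g\in\Gamma:gx,gy\in A\}|$. For every non-empty $X\subseteq A$, at least $d^{-C}|X|^2$ pairs $(x,y)\in X\times X$ satisfy
\begin{equation}\label{eq:key}
\rho(x,y)\le d^C\frac{|A+A|}{|X|}.
\end{equation}
Consequently,
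\begin{equation}\label{eq:E3}
\sum_{g\in\Gamma}r_{A/A}(g)^3\le d^{2C}|A|^2|A+A|.
\end{equation}
\end{cor}

\begin{proof}
If the first claim fails, apply Lemma \ref{lem:cosets} to the set of pairs which violate \eqref{eq:key}. We get at least $d^{-C}|X|$ cosets, each containing more than $d^C|A+A|/|X|$ elements $gx+gy$ of $A+A$. This is impossible.

Now take $X=A_g=A\cap g^{-1}A$, a set of size $r_{A/A}(g)$. The first claim gives
$$|A_g|^3\le d^{2C}|A+A|\sum_{x,y\in A_g}\frac1{\rho(x,y)}.$$
A pair $(x,y)\in A\times A$ lies in $A_g\times A_g$ for exactly $\rho(x,y)$ elements $g\in\Gamma$. Summing over $g$ proves \eqref{eq:E3}.
\end{proof}

\section{Finding a group of small rank}\label{sec:rank}

Fix $\eps\in(0,1)$. Here is the second main lemma.

\begin{lemma}\label{lem:rank}
There is a group $\Gamma\le K^\times$ of rank $\lesssim1$ such that at least $7N^2/8$ pairs $(x,z)\in A\times A$ satisfy
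$$|\{g\in\Gamma:gx\in A,\ z/g\in A\}|\ge\frac{N^{2-48\eps}}{16|AA|}.$$
\end{lemma}

For Theorem \ref{thm:main2} we need an easier companion statement.

\begin{lemma}\label{lem:T3rank}
There is a non-empty set $B\subseteq A$, contained in a coset of a group of rank $\lesssim1$, such that $T_3^\times(A)\le(N/|B|)^{3+\eps}\,T_3^\times(B)$.
\end{lemma}

In both cases we show that an extremal configuration has rapidly decaying tails in every direction, and then apply the following observation.

\begin{lemma}\label{lem:tails}
Let $u$ be a random variable in a real vector space which takes each of its values with probability at least $1/N$, and let $C_0,\gamma>0$ depend only on $\eps$. Suppose that, for every linear functional $\ell$ such that $\ell(u)$ has standard deviation $\sigma>0$, there is a function $q(L)\ge\P(|\ell(u)-\E\ell(u)|>L)$ with
$$q(C_0\sigma)\le\tfrac12,\qquad q(5L)\le q(L)^{1+\gamma}\quad(L\ge C_0\sigma).$$
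Then the values of $u$ span an affine space of dimension $\lesssim1$.
\end{lemma}

\begin{proof}
After $O_\eps(1+\log\log N)$ iterations, $q$ is less than $1/N$. So there is $R\lesssim1$ such that $|\ell(u)-\E\ell(u)|\le R\sigma$ always holds, for every $\ell$. Choose Euclidean coordinates on the affine span so that $u$ has mean zero and identity covariance. Taking $\ell=\langle\cdot,u_0\rangle$ shows that $|u_0|\le R$ for every value $u_0$. The dimension equals $\E|u|^2\le R^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:T3rank}]
Choose a non-empty $B\subseteq A$ maximising $T_3^\times(B)/|B|^{3+\eps}$, and write $T=T_3^\times(B)$. Every subset $B'$ of density $q$ in $B$ then has $T_3^\times(B')\le q^{3+\eps}T$.

Let $\ell:K^\times\to\mathbb R$ be a homomorphism. Let $B_L$ be the set of $b\in B$ for which $\ell(b)$ differs from its mean on $B$ by more than $L$, and let $q(L)=|B_L|/|B|$. The number of solutions of $b_1b_2b_3=b_4b_5b_6$ with some variable in $B_{5L}$ is
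$$T-T_3^\times(B\setminus B_{5L})\ge q(5L)T.$$
Each such solution has at least two variables in $B_L$. By H\"older's inequality on the dual group, the number of solutions with two specified variables in $B_L$ is at most $T_3^\times(B_L)^{1/3}T^{2/3}$. Hence
$$q(5L)\le15\,q(L)^{1+\eps/3}.$$
By Chebyshev's inequality, the image in $K^\times\otimes\mathbb R$ of a random element of $B$ satisfies the hypotheses of Lemma \ref{lem:tails}, with $\gamma=\eps/6$ and $C_0$ large.
\end{proof}

Lemma \ref{lem:rank} follows by iterating the next statement.

\begin{lemma}\label{lem:entropy}
Let $x$ be the image of a random element of $A$ under a map to a real vector space, and let $x'$ be an independent copy. If $H(x\mid x+x')>3\eps\log N$, then there is a subspace $U$ of dimension $\lesssim1$ with $H(x\mid x\bmod U)>\eps\log N$.
\end{lemma}

\begin{proof}
Take a partition of the support of $x$, and let $P$ be the part containing $x$. Take also a non-empty subset of the support, and let $u$ be an independent copy of $x$ conditioned to lie in it. Among the finitely many choices, fix one maximising
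$$\Psi=H(x\mid x+u,P)-\eps H(x\mid P)-\eps H(u).$$
The trivial choice shows that $\Psi>\eps\log N$. Let $U$ be spanned by the differences of the values of $u$. Then $x+u$ determines $x\bmod U$, so $H(x\mid x\bmod U)\ge\Psi$. It remains to bound the dimension of $U$.

Splitting a part $P_0$ cannot increase $\Psi$. Neither can splitting the support of $u$ and averaging over the two pieces. By the chain rule, this means that
\begin{align}
H(V\mid x+u,\,P=P_0)&\ge\eps H(V\mid P=P_0)&&\text{if $V$ is determined by $x$,}\label{eq:splitx}\\
H(V\mid x+u,\,P)&\ge\eps H(V)&&\text{if $V$ is determined by $u$,}\label{eq:splitu}
\end{align}
where $V$ is any event.

Fix a functional $\ell$ such that $\ell(u)$ has standard deviation $\sigma>0$. Let $\eta=\ell(u)-\E\ell(u)$, and let $\xi$ be $\ell(x)$ minus a median of $\ell(x)$ conditional on $P$. Note that $x+u$ and $P$ determine $\xi+\eta$. Put
$$q(L)=\max\Bigl\{\P(|\eta|>L),\ \max_{P_0}\P(|\xi|>L\mid P=P_0)\Bigr\}.$$

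Let $k$ be a large integer, and condition on $P=P_0$. For some $t\in\{2k\sigma,4k\sigma,\dots,2k^2\sigma\}$, the event $t-k\sigma<\xi\le t+k\sigma$ has probability at most $1/k$. By Chebyshev's inequality, the events $V=\{\xi>t\}$ and $\{\xi+\eta>t\}$ then differ with probability at most $2/k$. So \eqref{eq:splitx} and Fano's inequality give $\eps H(V\mid P=P_0)\ll(\log k)/k$. As $V$ has conditional probability at most $1/2$, that probability tends to zero as $k\to\infty$. The lower tail is treated in the same way. Therefore $q(C_0\sigma)$ is as small as we wish, once $C_0$ is large enough in terms of $\eps$ and the desired bound.

Now suppose that $q=q(L)\le\eps/15$. Let $V$ be either $\{|\eta|>4L\}$, or $\{|\xi|>4L\}$ with everything conditioned on $P=P_0$. Let $p\le q$ be its probability, and assume that $p>0$. The event $V'=\{|\xi+\eta|>2L\}$ has probability at most $2q$. By independence, $\P(V\setminus V')\le pq$. An event of probability $a$ has entropy between $a\log(1/a)$ and $a\log(e/a)$. Hence \eqref{eq:splitx} or \eqref{eq:splitu} gives
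$$\eps p\log\frac1p\le H(V\mid 1_{V'})\le p\log\frac{2eq}p+pq\log\frac e{pq}.$$
Since $q\log(e/pq)\le1+(\eps/2)\log(1/p)$, it follows that $p^{1-\eps/2}\le2e^2q\le15q$. We conclude that
$$q(5L)\le q(4L)\le(15\,q(L))^{1+\eps/2}.$$
Thus Lemma \ref{lem:tails} applies, with $\gamma=\eps/4$ and $C_0$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
Let $x,z$ be random elements of $A$. Let $\bar x,\bar z$ be their images in a quotient of $K^\times\otimes\mathbb R$, initially the whole space. While $H(\bar x\mid\bar x+\bar z)>3\eps\log N$, pass to the further quotient by the subspace from Lemma \ref{lem:entropy}. Each step lowers $H(\bar x)$ by more than $\eps\log N$, so there are at most $1/\eps$ steps. Let $\Gamma$ be the kernel of the map from $K^\times$ to the final quotient. It has rank $\lesssim1$.

Write $\nu(x,z)$ for the cardinality in the statement. Given the product $xz$, the pair $(x,z)$ is uniform on its representations. Hence
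$$\E\log\frac{r_{AA}(xz)}{\nu(x,z)}=H(\bar x\mid xz)\le H(\bar x\mid\bar x+\bar z)\le3\eps\log N.$$
The logarithm is non-negative, so $\nu(x,z)<N^{-48\eps}r_{AA}(xz)$ with probability at most $1/16$. Also, $r_{AA}(xz)<N^2/(16|AA|)$ with probability at most $1/16$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:thm2}

Fix $\eps\in(0,1)$ and write $Q=|A+A|$. Let $B$ be given by Lemma \ref{lem:T3rank}, so that $B$ lies in a coset of a group of rank at most $d$, with $2\le d\lesssim1$. Put $n=|B|$, $r=r_{B/B}$ and $T=T_3^\times(B)$. It suffices to show that
\begin{equation}\label{eq:goal}
T\lesssim N^\eps Qn^3,
\end{equation}
since then $T_3^\times(A)\lesssim N^{3+2\eps}Q$, and $\eps$ is arbitrary.

Consider the positive semidefinite form
$$J(f_1,f_2)=\sum_{\lambda,\lambda'}f_1(\lambda)f_2(\lambda')r(\lambda/\lambda')=\sum_{y\in K^\times}\Bigl(\sum_{b\in B}f_1(y/b)\Bigr)\Bigl(\sum_{b\in B}f_2(y/b)\Bigr).$$
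We have $T=J(r,r)$. Let $r_\Delta=r\cdot1_{r<\Delta}$ and $T(\Delta)=J(r_\Delta,r_\Delta)$. We claim that
\begin{equation}\label{eq:rec}
T(\Delta)\lesssim N^\eps Qn^3+\bigl(T\cdot T(\Delta N^{-\eps})\bigr)^{1/2}.
\end{equation}

We may assume that $\Delta>1$. By dyadic pigeonholing and the triangle inequality, there is $\Delta'<\Delta$ such that the set $P=\{\lambda:\Delta'\le r(\lambda)<2\Delta'\}$ satisfies
$$T(\Delta)\lesssim\Delta'^2J(1_P,1_P)=\Delta'^2\sum_y|X_y|^2,\qquad X_y=\{b\in B:y/b\in P\}.$$
Note that $\Delta'\sum_y|X_y|=\Delta'|P|n\le n^3$. So those $y$ with $|X_y|\le d^CN^\eps Q/\Delta$ contribute at most $d^CN^\eps Qn^3$.

For each remaining $y$, apply Corollary \ref{cor:key} to the subset $X_y$ of $B$. Since $B$ lies in one coset, $\rho(b,b')=r(b/b')$. Thus at least $d^{-C}|X_y|^2$ pairs $b,b'\in X_y$ have $r(b/b')<\Delta N^{-\eps}$. Count the triples $(y,b,b')$ according to $\lambda=y/b$ and $\lambda'=y/b'$. This shows that the remaining $y$ contribute at most
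$$d^C\sum_{\lambda,\lambda'}r(\lambda)r(\lambda')\,r_{\Delta N^{-\eps}}(\lambda/\lambda')=d^CJ(r,r_{\Delta N^{-\eps}}),$$
where we have replaced $\lambda'$ by $\lambda/\lambda'$. The Cauchy--Schwarz inequality for $J$ now gives \eqref{eq:rec}.

Put $a=N^\eps Qn^3/T$. We may assume that $a\le1$. Let $t_j=T(2nN^{-j\eps})/T$ and $k=\lceil2/\eps\rceil$, so that $t_0=1$ and $t_k=0$. By \eqref{eq:rec}, there is $\Lambda$ with $1\le\Lambda\lesssim1$ and
$$t_j\le\Lambda\bigl(a+t_{j+1}^{1/2}\bigr).$$
By induction, $t_{k-j}\le4\Lambda^2a^{2^{-j}}$. Taking $j=k$ gives $a\gtrsim1$, which is \eqref{eq:goal}. \qed

\section{Proof of Theorem \ref{thm:main1}}\label{sec:thm1}

Fix $\eps\in(0,1)$, and let $\Gamma$ be the group from Lemma \ref{lem:rank}. Its rank is at most $d$, with $2\le d\lesssim1$. Write
$$Q=|A+A|,\qquad\tau=\frac{N^{2-48\eps}}{16|AA|}.$$
The set $A\times A$ is partitioned into the classes
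$$[x,z]=\{(gx,z/g):g\in\Gamma\}\cap(A\times A).$$
Call a class, and each pair in it, \emph{good} if the class has at least $\tau$ elements. There are at most $N^2/\tau$ good classes, and they contain at least $7N^2/8$ pairs. Let $A'$ be the set of $z\in A$ such that $(x,z)$ is good for at least $3N/4$ elements $x\in A$. Then $|A'|\ge N/2$, and so $A'\times A'$ contains at least $N^2/8$ good pairs.

We need one more application of Corollary \ref{cor:key}.

\begin{lemma}\label{lem:rect}
There is a set $\mathcal R$ of solutions $(z,z',u,u')\in(A')^4$ to $zu=z'u'$ such that $|\mathcal R|\gtrsim N^2\tau$, and each value of $(z,z')$ occurs in $\lesssim Q^{1/2}$ elements of $\mathcal R$.
\end{lemma}

\begin{proof}
For $g\in\Gamma$ let $X_g=A'\cap g^{-1}A'$. By the Cauchy--Schwarz inequality over the good classes,
$$\sum_{g\in\Gamma}|X_g|^2=\sum_{\text{classes }\mathcal C}|\mathcal C\cap(A'\times A')|^2\ge\frac{(N^2/8)^2}{N^2/\tau}=\frac{N^2\tau}{64}.$$

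Suppose that the $g$ with $|X_g|\le Q^{1/2}$ contribute at least half of the sum on the left. For these $g$, take all quadruples $(gx,x,y,gy)$ with $x,y\in X_g$. The first two entries determine $g$ and $x$, and leave at most $Q^{1/2}$ choices for $y$.

Otherwise, use the $g$ with $|X_g|>Q^{1/2}$. By Corollary \ref{cor:key}, at least $d^{-C}|X_g|^2$ pairs $x,y\in X_g$ satisfy $\rho(x,y)\le d^CQ^{1/2}$. Take the corresponding quadruples $(x,y,gy,gx)$. The first two entries leave at most $\rho(x,y)$ choices for $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $\Omega$ be the set of $(x,z,z',u,u')\in A\times\mathcal R$ such that $(x,z)$ and $(x,z')$ are both good. As $z,z'\in A'$, we have
$$|\Omega|\ge N|\mathcal R|/2\gtrsim N^3\tau.$$
Define a map on $\Omega$ by
$$\pi(x,z,z',u,u')=\bigl([x,z],[x,z'],u,u'\bigr).$$

If two quintuples have the same image, then the second equals $(gx,z/g,z'/g,u,u')$ for some $g\in\Gamma$. Given $g$, there are at most $r_{A/A}(g)^3$ choices of $(x,z,z')$, and then $\lesssim Q^{1/2}$ choices of $(u,u')$. By \eqref{eq:E3}, the number of such ordered pairs of quintuples is $\lesssim N^2Q^{3/2}$. The Cauchy--Schwarz inequality therefore gives
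$$|\pi(\Omega)|\gtrsim\frac{|\Omega|^2}{N^2Q^{3/2}}\gtrsim\frac{N^4\tau^2}{Q^{3/2}}.$$

For each element of $\pi(\Omega)$, there are at least $\tau^2$ ways to choose $(a,b)\in[x,z]$ and $(a',b')\in[x,z']$. Each choice satisfies
$$abu=xzu=xz'u'=a'b'u',$$
and the resulting sextuples are all distinct. By Theorem \ref{thm:main2},
$$\frac{N^4\tau^4}{Q^{3/2}}\lesssim T_3^\times(A)\ll_\eps N^{3+\eps}Q.$$
Hence $Q^5\gtrsim N^{2-2\eps}\tau^8$. Substituting the value of $\tau$, we obtain
$$|A+A|^5|AA|^8\gtrsim N^{18-386\eps}.$$
Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
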